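\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[total={6.25truein,9truein},centering]{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
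\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Sup-norms over function fields]{The sup-norm exponent for quaternion orders\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sharp exponent in the level aspect sup-norm problem for arbitrary quaternion orders over a global function field of odd characteristic. It is $1/6$ for every division algebra and $1/4$ for $\GL_2$. For cusp forms of squarefree level on $\GL_2$ we obtain the exponent $1/6$, improving Sawin's $1/4+O(1/\log q)$. The proofs rest on the period formula of Chuang and Wei and on a Lindel\"of bound for Rankin-Selberg $L$--functions. Over $\Q$, we show that the Lindel\"of hypothesis would lower the Iwaniec-Sarnak exponent from $5/24$ to $1/6$.
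\end{abstract}

\maketitle

\section{Introduction and statement of results}

In \cite{IS}, Iwaniec and Sarnak showed that Hecke eigenfunctions on arithmetic surfaces have smaller sup-norms than the local geometry of the surface would allow. The level aspect of this problem, in which the surface varies, was opened up by Blomer and Holowinsky \cite{BHo}. Saha \cite{Sa} formulated it for arbitrary orders: if a Hecke eigenform $\phi$ on a quaternion algebra transforms by a character under the units of an order of level $N$, how large can $\nm{\phi}_\infty/\nm{\phi}_2$ be in terms of $N$? Savings over the trivial exponent $1/2$ are known in many cases, but to our knowledge the best exponent has not been found for any division algebra.

In this paper we will answer this question over every global function field of odd characteristic. The best exponent is $1/6$ for a division algebra and $1/4$ for the matrix algebra; see Theorems \ref{division} and \ref{split}. The idea is that every point of the adelic quotient lies on a torus orbit of small discriminant $D$, while the Riemann hypothesis limits the $L^2$-mass of $\phi$ on such an orbit. This bounds the value at the point by essentially the fourth root of the norm of $D$; see Theorem \ref{pointwise}.

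We apply these results to eigenfunctions on supersingular Drinfeld modules. We also prove a conditional version over $\Q$ which includes the eigenvalue aspect; see Theorem \ref{classical}.

\subsection{Orders and eigenforms over function fields}\label{setup}

Let $q$ be odd, let $X$ be a smooth projective geometrically connected curve over $\F_q$ of genus $g_X$, and let $k=\F_q(X)$, with adele ring $\A$. For a place $v$ we write $k_v$, $O_v$, $\varpi_v$ and $q_v$ for the completion, its ring of integers, a uniformizer and the order of the residue field. For a divisor $D$ we put $\nm{D}:=q^{\deg(D)}$. Unless indicated otherwise, implied constants depend only on $k$ and on $\eps>0$, whose value may change from line to line.

Let $B$ be a quaternion algebra over $k$, with reduced trace $\trd$ and reduced norm $\nrd$. Let $B^0$ be its trace zero subspace, and let $G$ be the algebraic group $B^\times/\mathbb{G}_m$. By an \emph{order} we mean a compact open subring $R=\prod_vR_v$ of $B_\A$, where each $R_v$ is an $O_v$-order of $B_v$. Since $2$ is a unit, $R_v=O_v\oplus R_v^0$, where $R_v^0$ is the trace zero part. The \emph{level} of $R$ is its reduced discriminant $N=\sum_vn_v\,v$, given by
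\[
2n_v=\ord_v\det\big(\trd(x_ix_j)\big)
\]
for any basis $x_1,x_2,x_3$ of $R_v^0$. Thus $N$ includes the discriminant of $B$. The index of $R_v$ in a maximal order is $q_v^{n_v}$ if $B_v$ is split and $q_v^{n_v-1}$ otherwise. We put
\[
N_0:=\sum_v\lfloor n_v/2\rfloor\,v .
\]

\begin{definition}
Let $\pi$ be an irreducible infinite dimensional automorphic representation of $B_\A^\times$ with unitary central character $\omega$, cuspidal if $B$ is split. A nonzero $\phi\in\pi$ is an \emph{eigenform for $R$} if there is a character $\xi$ of $R^\times$ such that $\phi(gr)=\xi(r)\phi(g)$ for all $g\in B_\A^\times$ and $r\in R^\times$.
\end{definition}

Newforms of any conductor and central character are eigenforms for Eichler orders. The definition also covers oldforms, minimal vectors and microlocal lifts (see \cite{Sa}). Inner products and the norm $\nm{\phi}_2$ are always taken with respect to the invariant \emph{probability} measure on $G(k)\backslash G(\A)$.

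\subsection{Sup-norms of eigenforms}

Our main results are the following two theorems.

\begin{theorem}\label{division}
Let $B$ be a division algebra.
\begin{enumerate}
\item If $\phi$ is an eigenform for an order of level $N$, then
\[
\nm{\phi}_\infty\ll\nm{N}^{1/6+\eps}\nm{\phi}_2 .
\]
The implied constant is independent of $B$, $R$, $\pi$ and $\xi$.
\item There are orders of $B$ with $\nm{N}\to\infty$, and eigenforms for them with trivial $\xi$, such that $\nm{\phi}_\infty\gg_B\nm{N}^{1/6}\nm{\phi}_2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{split}
Let $B=\Mat_2(k)$.
\begin{enumerate}
\item If $\phi$ is an eigenform for an order of level $N$, then
\[
\nm{\phi}_\infty\ll\nm{N}^{\eps}\big(\nm{N}^{1/6}+\nm{N_0}^{1/2}\big)\nm{\phi}_2 .
\]
In particular, the exponent $1/4+\eps$ is admissible for all $N$, and $1/6+\eps$ is admissible for squarefree $N$.
\item There are newforms of conductor $N$ with $\nm{N}\to\infty$ and $\nm{\phi}_\infty\gg\nm{N}^{1/4-\eps}\nm{\phi}_2$.
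\end{enumerate}
\end{theorem}

Both upper bounds will follow from a pointwise estimate. By a \emph{quadratic subalgebra} of $B$ we mean a subalgebra which is a quadratic field extension of $k$ or is isomorphic to $k\times k$.

\begin{theorem}\label{pointwise}
Let $\phi$ be an eigenform for an order $R$ of level $N$ in any quaternion algebra $B$. Let $g\in B_\A^\times$, let $K\subset B$ be a quadratic subalgebra, and let $D$ be the discriminant of the quadratic order $K_\A\cap gRg^{-1}$. Then
\[
|\phi(g)|\ll\nm{N}^{\eps}\nm{D}^{1/4+\eps}\nm{\phi}_2 .
\]
\end{theorem}

\begin{remark}
The closest earlier result is due to Sawin \cite[Thm.~1.1]{Saw}. For newforms of squarefree level on $\GL_2$ over $\F_q(t)$, under a condition on the central character, he obtained the exponent
\[
\log_q\frac{2\sqrt q+2}{\sqrt{2\sqrt q+1}},
\]
which exceeds $1/4$ and tends to $1/4$ as $q\to\infty$. He also raised the possibility of reaching $1/4$ for all levels. Theorem \ref{split} does this for each odd $q$.

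Over $\Q$, Saha \cite{Sa} obtained the exponent $11/24$ for arbitrary orders in an indefinite division algebra, and $1/3$ for orders of squarefull index. For newforms of squarefree level, the exponent $1/3$ of Harcos and Templier \cite{HT} and Blomer and Michel \cite{BM} was lowered to $1/4$ by Khayutin, Nelson and Steiner \cite{KNS}, who expected their method to give $1/4$ over function fields as well. For newforms with trivial character in the depth aspect, the exponent $5/24$ is due to Hu and Saha \cite{HS} for division algebras and to Assing and Toma \cite{AsT} for $\GL_2$.
\end{remark}

\begin{remark}
Our exponents are sharp for the full class of eigenforms. For newforms with trivial central character and squarefree level one expects the bound $\nm{N}^\eps$, which we do not prove; the forms in Theorem \ref{division}(2) are not newforms. Likewise, the term $\nm{N_0}^{1/2}$ in Theorem \ref{split} takes no account of $\xi$, and \cite{AsT} suggests that it can be lowered when $\xi$ is trivial. Theorem \ref{split}(2) is the function field version of a result of Templier \cite{T1}.
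\end{remark}

\begin{remark}
It is well known that Waldspurger's formula and the Lindel\"of hypothesis bound a newform at a \emph{fixed} CM point (see e.g.\ \cite{T1}). The same formula is used to study $L^2$-norms on Heegner points and closed geodesics in \cite{LMY, AA}. Over $\F_q(t)$, El-Guindy, Masri, Papanikolas and Zeng \cite{EMPZ} combined a period formula with a Lindel\"of bound to estimate Weyl sums over Gross points. What we need in Theorem \ref{pointwise} is uniformity in the order, the vector and the torus, with no coprimality condition on $N$ and $D$. The existence of a quadratic suborder of discriminant $O(N^{2/3})$ was used by Elkies \cite{El} for definite maximal orders over $\Q$, and the successive minima of the trace zero lattice enter the counting arguments of \cite{BM, KNS}.
\end{remark}

\subsection{Supersingular Drinfeld modules and Hecke-Maass forms}

Let $P\in\F_q[t]$ be monic and irreducible. The isomorphism classes of supersingular Drinfeld modules of rank $2$ in characteristic $P$ correspond to the ideal classes of a maximal order in the quaternion algebra ramified at $P$ and $\infty$ (see \cite{Ge}). Let $\mu_P$ be the probability measure on this set which weights a module by the reciprocal of the order of its automorphism group. By multiplicity one, a nonconstant eigenfunction of all Hecke operators is an eigenform for an order of level $P+\infty$. Theorem \ref{division} therefore gives the following.

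\begin{corollary}
If $\phi$ is a nonconstant Hecke eigenfunction on the supersingular Drinfeld modules in characteristic $P$, then $\max|\phi|\ll\nm{P}^{1/6+\eps}\nm{\phi}_{L^2(\mu_P)}$.
\end{corollary}

Over $\Q$ our argument is conditional. By the \emph{Lindel\"of hypothesis} we mean the bound $L(1/2,\Pi\times\chi)\ll_\eps C^{\eps}$, where $C$ is the analytic conductor, for all cuspidal $\Pi$ on $\PGL_2$ over $\Q$, all \'etale quadratic $\Q$-algebras $K$, and all unitary characters $\chi$ of $K_\A^\times/K^\times\A_\Q^\times$.

\begin{theorem}\label{classical}
Assume the Lindel\"of hypothesis.
\begin{enumerate}
\item Let $R$ be an order of reduced discriminant $N$ in a quaternion division algebra $B$ over $\Q$. Let $\phi$ lie in an irreducible infinite dimensional automorphic representation of $G=B^\times/\mathbb{G}_m$. Suppose that $\phi$ is fixed by $\widehat R^\times$ and by a maximal compact torus of $G(\R)$, and has Laplace eigenvalue $\lambda\geq0$. Then
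\[
\nm{\phi}_\infty\ll_\eps\big((1+\lambda)N\big)^{1/6+\eps}\nm{\phi}_2 .
\]
\item Every Hecke-Maass cusp form $\phi$ for $\SL_2(\Z)$ of eigenvalue $\lambda$ satisfies $\nm{\phi}_\infty\ll_\eps\lambda^{1/6+\eps}\nm{\phi}_2$.
\end{enumerate}
\end{theorem}

\begin{remark}
The unconditional exponent in \cite{IS} is $5/24$. Blomer \cite{Bl} proved the exponent $1/6$ unconditionally for Eisenstein series on compact sets.
\end{remark}

\section{Deducing the upper bounds from Theorem \ref{pointwise}}

The order $gRg^{-1}$ has the same level as $R$. Hence Theorems \ref{division}(1) and \ref{split}(1) follow from Theorem \ref{pointwise} and the next proposition, applied to $gRg^{-1}$ for each $g$.

\begin{proposition}\label{small}
Let $R$ be an order of level $N$. There is a quadratic subalgebra $K\subset B$ for which the discriminant $D$ of $K_\A\cap R$ satisfies
\[
\deg(D)\leq
\begin{cases}
\frac23\deg(N)+2g_X,&\text{if $B$ is a division algebra,}\\[2pt]
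\max\big\{\frac23\deg(N),\,2\deg(N_0)\big\}+6g_X,&\text{if $B$ is split.}
\end{cases}
\]
\end{proposition}

\begin{proof}
The lattices $R_v^0$ define a vector bundle $\cL$ of rank $3$ on $X$ with generic fiber $B^0$. The trace form gives an injection $\cL\to\cL^\vee$ whose cokernel has degree $2\deg(N)$, so $\deg(\cL)=-\deg(N)$.

For nonzero $y\in B^0$, let $\cL_y\subset\cL$ be the saturated line subbundle with generic fiber $ky$, and put $h(y):=-\deg(\cL_y)$. If $y$ is a global section of $\cL(E)$ for a divisor $E$, then $h(y)\leq\deg(E)$. Suppose that $y^2\neq0$. Then $K=k[y]$ is a quadratic subalgebra, and $K_v\cap R_v=O_v[y_v]$, where $y_v$ generates $k_vy\cap R_v^0$. The discriminant $D=\sum_v\ord_v(y_v^2)\,v$ is thus the divisor of the multiplication map $\cL_y^{\otimes2}\to\cO_X$, and
\begin{equation}\label{disc}
\deg(D)=2h(y).
\end{equation}

The curve $X$ has divisors of every degree. Choose $E$ of degree $\lfloor\deg(N)/3\rfloor+g_X$. By Riemann-Roch,
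\[
\dim H^0(X,\cL(E))\geq-\deg(N)+3\deg(E)+3(1-g_X)\geq1 .
\]
So there is a nonzero $y$ with $h(y)\leq\deg(N)/3+g_X$. If $y^2\neq0$ we are done by \eqref{disc}. This is always the case in a division algebra.

Suppose now that $y^2=0$, and identify $B$ with $\Mat_2(k)$ so that $y=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Let $\cL'\subset\cL$ be the rank $2$ subbundle of upper triangular matrices. The eigenvalues of an element of $R_v$ are integral, so the upper left entry identifies $\cL'/\cL_y$ with $\cO_X(-C)$ for an effective divisor $C$.

We claim that $C\leq N_0$. Choose a basis of $R_v^0$ adapted to $\cL_y\subset\cL'\subset\cL$, say
\[
x_1=\begin{pmatrix}0&\beta\\0&0\end{pmatrix},\qquad
x_2=\begin{pmatrix}\alpha&*\\0&-\alpha\end{pmatrix},\qquad
x_3=\begin{pmatrix}*&*\\ \gamma&*\end{pmatrix}.
\]
The multiplicity of $v$ in $C$ is $\ord_v(\alpha)$. The Gram determinant is $-2(\alpha\beta\gamma)^2$, so $n_v=\ord_v(\alpha\beta\gamma)$. Since $R_v$ is a ring, $x_1x_3-x_3x_1\in R_v^0$. This matrix is upper triangular with upper left entry $\beta\gamma$. Hence $\alpha$ divides $\beta\gamma$, and $2\ord_v(\alpha)\leq n_v$ as claimed.

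Choose $E'$ of degree $\max\{h(y)+2g_X-1,\ \deg(C)+g_X\}$. Then $H^1(X,\cL_y(E'))=0$, and $\cO_X(E'-C)$ has a nonzero section. This section lifts to a section $y'$ of $\cL'(E')$ with nonzero diagonal. Thus $y'^2\neq0$ and
\[
h(y')\leq\deg(E')\leq\max\{\deg(N)/3,\ \deg(N_0)\}+3g_X .
\]
We conclude by applying \eqref{disc} to $y'$.
\end{proof}

\section{Rankin-Selberg $L$--functions and their conductors}\label{Lfunctions}

In proving Theorem \ref{pointwise} we may replace $(\phi,R)$ by $(\pi(g)\phi,gRg^{-1})$, and so assume that $g=1$. We keep the following notation through \S\ref{proofpointwise}. Let $\cO:=K_\A\cap R$, with discriminant $D=\sum_vd_v\,v$. Let $\fd$ be the discriminant of $K/k$, let $O_{K_v}$ be the maximal order of $K_v$, and put
\[
\Delta:=\nm{N}\nm{D}.
\]
Fix a nontrivial character $\psi$ of $\A/k$ and a nonempty finite set of places $S_0$ outside which $\psi$ is unramified. Let $S$ be the union of $S_0$ and the support of $N+D$. For each constant $c\geq 1$ the divisor bound gives
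\begin{equation}\label{divisor}
\prod_{v\in S}c\,(n_v+1)\ll_c\Delta^\eps .
\end{equation}
Let $\cX$ be the set of unitary characters $\chi$ of $K^\times\backslash K_\A^\times$ such that
\[
\chi|_{\A^\times}=\omega^{-1}\qquad\text{and}\qquad\chi|_{\cO^\times}=\xi^{-1}|_{\cO^\times}.
\]

The conductors of $\xi$, $\pi$ and $\chi$ are not bounded in terms of $\Delta$, but they become so after a local twist. For each $v$ choose a maximal order $M_v\supset R_v$. Put $U_v(0):=M_v^\times$, and $U_v(j):=1+\varpi_v^jM_v$ for $j\geq1$.

\begin{lemma}\label{twist}
For each $v$ we have $U_v(5n_v)\subset R_v^\times$, and there is a unitary character $\mu_v$ of $k_v^\times$ such that $\xi=\mu_v\circ\nrd$ on $U_v(5n_v)$.
\end{lemma}

\begin{proof}
We omit $v$ from the notation. The inclusion holds because $\varpi^nM\subset R$. It then suffices to show that $\xi$ is trivial on the elements of $U(5n)$ of reduced norm $1$. If $n=0$, then $R^\times\cong\GL_2(O)$, whose commutator subgroup is $\SL_2(O)$ because $q$ is odd.

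Let $n\geq1$ and $a:=n+1$, so that $U(a)\subset R^\times$. The lattice $M^0$ has a basis $\mathbf i,\mathbf j,\mathbf{ij}$ with $\mathbf{ij}=-\mathbf{ji}$, $\ord(\mathbf i^2)=0$ and $\ord(\mathbf j^2)\in\{0,1\}$. Hence every element of $\varpi M^0$ is a sum of brackets $[x,y]=xy-yx$ with $x,y\in M^0$.

Let $u=1+\varpi^sz$ have reduced norm $1$, where $z\in M$ and $s\geq2a+1$. Then $\trd(z)\in\varpi^sO$, so $\varpi z\equiv\sum_l[x_l,y_l]\pmod{\varpi^2M}$ for some $x_l,y_l\in M^0$. The elements $1+\varpi^ax_l$ and $1+\varpi^{s-1-a}y_l$ lie in $U(a)$. Since $a\geq2$, their group commutator is congruent to $1+\varpi^{s-1}[x_l,y_l]$ modulo $\varpi^{s+1}M$. Thus $u$ is a product of commutators in $R^\times$ and an element of $U(s+1)$ of reduced norm $1$. We iterate this and use the continuity of $\xi$ to get $\xi(u)=1$. Finally, $2a+1\leq5n$.
\end{proof}

The $L$--functions of $\pi$ are those of its Jacquet-Langlands transfer, which is cuspidal. Fix an isomorphism $\overline{\Q}_\ell\cong\C$. By Drinfeld \cite{Dr} and Lafforgue \cite{La}, this transfer is tempered at every place. Moreover, it corresponds to an irreducible two dimensional $\ell$-adic representation $\rho$ of the Weil group of $k$, pure of weight $0$, compatibly with the local correspondences. For $\chi\in\cX$ we have
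\[
L(s,\pi\times\chi)=L(s,\rho\otimes\Ind\chi),\qquad L(s,\Ad\pi)=L(s,\Ad\rho).
\]
Here $\Ad\rho$ has dimension $3$, and $\Ind\chi$ means $\chi_1\oplus\chi_2$ if $K=k\times k$ and $\chi=(\chi_1,\chi_2)$. A superscript $S$ indicates that the Euler factors at $S$ are omitted.

\begin{lemma}\label{swan}
Let $\sigma$ be $\Ad\rho$, or $\rho\otimes\Ind\chi$ with $\chi\in\cX$. Then $\sigma$ is unramified outside $S$, and its Swan conductors satisfy $\Sw_v(\sigma)\ll n_v+d_v$.
\end{lemma}

\begin{proof}
The local representation $\sigma_v$ does not change if we replace $\pi_v$ and $\chi_v$ by
\begin{equation}\label{primes}
\pi_v':=\pi_v\otimes(\mu_v^{-1}\circ\nrd),\qquad\chi_v':=\chi_v\cdot(\mu_v\circ\nrd).
\end{equation}
By Lemma \ref{twist}, $\pi_v'$ has a nonzero vector fixed by $U_v(5n_v)$, and $\chi_v'$ is trivial on $K_v\cap U_v(5n_v)$. If $n_v=d_v=0$, then $K_v$, $\pi_v'$ and $\chi_v'$ are therefore unramified.

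In general, the relation between level and conductor (see \cite{BH}) shows that $\pi_v'$ has conductor exponent $O(n_v)$. The character $\chi_v'$ is trivial on $1+\varpi_v^{5n_v+d_v+1}O_{K_v}$, and $K_v/k_v$ is tame. The lemma follows because the largest slope of a tensor product is at most the largest slope of its factors.
\end{proof}

Let $\sigma$ be as in Lemma \ref{swan}, viewed as a lisse Weil sheaf on the affine curve $X\setminus S$. Grothendieck's trace formula and Deligne's theorem \cite{De} give
\begin{equation}\label{PQ}
L^S(s,\sigma)=\frac{1}{Q(q^{-s})}\prod_{j=1}^{m}\big(1-z_jq^{\frac12-s}\big),\qquad|z_j|\leq1 .
\end{equation}
The product comes from $H^1_c$. The polynomial $Q$ comes from $H^2_c$, so it has degree at most $4$ and its inverse roots have absolute value $q$. By the Grothendieck-Ogg-Shafarevich formula and Lemma \ref{swan},
\begin{equation}\label{degree}
m\ll1+\log\Delta .
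\end{equation}
The trace formula over $\F_{q^n}$ also gives
\begin{equation}\label{powersums}
\Big|\sum_{j=1}^m z_j^n\Big|\leq q^{-n/2}\big(4\,\#X(\F_{q^n})+4q^n\big)\ll q^{n/2}.
\end{equation}
Since $\rho$ is irreducible, it is either geometrically irreducible, or geometrically the sum of two distinct characters which are exchanged by Frobenius. For $\sigma=\Ad\rho$ we have $Q(u)=1$ in the first case and $Q(u)=1+qu$ in the second.

\section{Bounding the values $L^S(1/2,\pi\times\chi)$ and $L^S(1,\Ad\pi)$}

The first estimate below is a Lindel\"of bound. Such bounds were proved for quadratic characters in \cite[Thm.~3.3]{AT}, and for forms of Drinfeld type twisted by class group characters in \cite[Thm.~4.1]{EMPZ}. We need to allow arbitrary ramification, so we include a proof.

\begin{proposition}\label{lindelof}
Uniformly for $\chi\in\cX$, we have $|L^S(1/2,\pi\times\chi)|\ll\Delta^\eps$. Moreover,
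\[
\Delta^{-\eps}\ll|L^S(1,\Ad\pi)|\ll\Delta^{\eps}.
\]
The latter estimate does not involve $K$, and holds with $D$ replaced by $0$.
\end{proposition}

\begin{proof}
Let $0<r<1$ and $J\geq1$. We use \eqref{powersums} for $n\leq J$ and the trivial bound $m$ for $n>J$ to get
\begin{equation}\label{logsum}
\Big|\sum_{j=1}^m\log|1-rz_j|\Big|\leq\sum_{n=1}^\infty\frac{r^n}{n}\Big|\sum_{j=1}^mz_j^n\Big|\leq O_J(1)+\frac{m\,r^J}{1-r}.
\end{equation}
For fixed $r$ and suitable $J$, the right side is at most $\eps m+O_{r,\eps}(1)$. For $\sigma=\Ad\rho$ we have $Q(q^{-1})\in\{1,2\}$. Taking $r=q^{-1/2}$ and using \eqref{PQ} and \eqref{degree} proves the second assertion.

For $|z|\leq1$ we have
\[
|1-rz|^2-r|1-z|^2=(1-r)(1-r|z|^2)\geq0 .
\]
Choose $r=e^{-2\eps}$. Then
\[
\prod_{j=1}^m|1-z_j|\leq e^{\eps m}\prod_{j=1}^m|1-rz_j|\ll e^{2\eps m}
\]
by \eqref{logsum}. Since $|Q(q^{-1/2})|\geq(\sqrt3-1)^4$, the first assertion follows from \eqref{PQ} and \eqref{degree}.
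\end{proof}

\section{The function field analog of Waldspurger's formula}

In this section we state the period formula and rewrite it in terms of a single matrix coefficient. This will allow us to sum over $\chi$ without computing any ramified local integral.

Let $T\subset G$ be the torus $K^\times/\mathbb{G}_m$, and put $T_v:=K_v^\times/k_v^\times$ and $[T]:=T(k)\backslash T(\A)$. We give $T_v$ the Haar measure for which the image $T_v^0$ of $O_{K_v}^\times$ has volume $1$, and we give $T(\A)$ and $[T]$ the resulting measures. Let $\eta$ be the quadratic character attached to $K$, which is trivial if $K$ is split. For a unitary character $\chi$ of $K^\times\backslash K_\A^\times$ extending $\omega^{-1}$, define
\[
P_\chi(\phi):=\int_{[T]}\phi(t)\chi(t)\,dt .
\]

Chuang and Wei \cite[Thm.~0.1]{CW} proved the following analog of Waldspurger's formula \cite{Wa}, both when $K$ is a field and when it is split. If $\phi=\otimes_v\phi_v$ is a pure tensor, then
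\begin{equation}\label{CW}
\frac{|P_\chi(\phi)|^2}{\nm{\phi}_2^2}=q^{g_X-1}\nm{\fd}^{1/2}\,\frac{\zeta_k(2)L(1/2,\pi\times\chi)}{L(1,\Ad\pi)}\prod_v\alpha_v,
\end{equation}
where
\[
\alpha_v:=\frac{L_v(1,\eta)L_v(1,\Ad\pi)}{\zeta_v(2)L_v(1/2,\pi\times\chi)}\int_{T_v}\frac{\langle\pi_v(t)\phi_v,\phi_v\rangle}{\langle\phi_v,\phi_v\rangle}\chi_v(t)\,dt .
\]
One has $\alpha_v=1$ if $B_v$, $K_v$ and $\chi_v$ are unramified and $\phi_v$ is fixed by the units of a maximal order containing $O_{K_v}$. The factor $q^{g_X-1}\nm{\fd}^{1/2}$ converts the Tamagawa measure used in \cite{CW} to ours. The formula is proved there as an identity of linear forms on $\pi\otimes\widetilde\pi$, so it extends by sesquilinearity to sums of pure tensors.

We return to our eigenform $\phi$, and define a function on $K_\A^\times$ by
\[
f(t):=
\begin{cases}
\langle\pi(t)\phi,\phi\rangle,&\text{if $t_v\in k_v^\times O_{K_v}^\times$ for all $v\notin S$,}\\
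0,&\text{otherwise.}
\end{cases}
\]
Its absolute value descends to $T(\A)$.

\begin{lemma}\label{coefficient}
The function $|f|$ is integrable on $T(\A)$, and uniformly in $t\in T(\A)$,
\[
\sum_{\gamma\in T(k)}|f(\gamma t)|\ll\Delta^\eps\nm{\phi}_2^2 .
\]
\end{lemma}

\begin{proof}
Let $T^c=\prod_vT_v^c$ be the maximal compact subgroup of $T(\A)$. Thus $T_v^c=T_v^0$ if $v$ splits in $K$, and $T_v^c=T_v$ otherwise. The map $\gamma\mapsto\gamma/\overline\gamma$ embeds $T(k)\cap T^c$ into the group of constants of $K$ of norm $1$. Hence
\begin{equation}\label{units}
\#(T(k)\cap T^c)\leq q+1 .
\end{equation}
Let $S'$ be the set of places in $S$ which split in $K$. For $v\in S'$ and $t_v=(t',t'')$, put $j_v:=\ord_v(t'/t'')$. The cosets of $T^c$ which meet the support of $|f|$ are distinguished by $(j_v)\in\Z^{S'}$.

Let $V_v\subset\pi_v$ be the subspace on which $U_v(5n_v)$ acts by $\mu_v\circ\nrd$. By Lemma \ref{twist}, $\phi\in\otimes_vV_v$. For $v\in S'$ the algebra $B_v$ is split and $\pi_v$ is tempered. The $M_v^\times$-translates of a vector in $V_v$ span a space of dimension at most
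\[
[M_v^\times:O_v^\times U_v(5n_v)]\leq q_v^{15n_v}.
\]
The bound of Cowling, Haagerup and Howe \cite{CHH} therefore gives
\[
|\langle\pi_v(t_v)u,u'\rangle|\leq q_v^{15n_v}\,\Xi_v(t_v)\,\nm{u}\nm{u'}\qquad(u,u'\in V_v),
\]
where $\Xi_v$ is Harish-Chandra's function for $M_v^\times$. If $t_v$ moves the vertex $M_v$ of the Bruhat-Tits tree a distance $r$, then
\[
\Xi_v(t_v)\leq(1+r)q_v^{-r/2}\leq2q_v^{-r/4}.
\]
Here $r\geq|j_v|$, since $|j_v|$ is the translation length of $t_v$.

This bounds the operator norm of the compression of $\pi_v(t_v)$ to $V_v$. That norm is also at most $1$, at every place. Operator norms multiply in a tensor product, so
\[
|f(t)|\leq\nm{\phi}_2^2\prod_{v\in S'}\min\big\{1,\ 2q_v^{15n_v-|j_v|/4}\big\}.
\]
The sum over $j_v\in\Z$ of the factor at $v$ is at most $120(n_v+1)$. Both assertions now follow from \eqref{units} and \eqref{divisor}.
\end{proof}

For unitary $\chi$ extending $\omega^{-1}$, define
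\[
I_\chi(\phi):=\int_{T(\A)}f(t)\chi(t)\,dt .
\]
The integrand is a positive definite function on an open subgroup of $T(\A)$, extended by zero. It is integrable, so $I_\chi(\phi)\geq0$.

Now let $\chi\in\cX$. For $v\notin S$ the space $V_v$ is a line. The factor $\alpha_v$ is unchanged by the twist \eqref{primes}, so it equals $1$ at these places. Thus \eqref{CW} becomes
\begin{equation}\label{period}
|P_\chi(\phi)|^2=q^{g_X-1}\nm{\fd}^{1/2}\Big(\prod_{v\in S}L_v(1,\eta)\Big)\frac{\zeta_k^S(2)L^S(1/2,\pi\times\chi)}{L^S(1,\Ad\pi)}\,I_\chi(\phi).
\end{equation}

\section{Proof of Theorem \ref{pointwise}}\label{proofpointwise}

Recall that we have reduced to $g=1$. Fix a unitary character $\chi_0$ of $K^\times\backslash K_\A^\times$ extending $\omega^{-1}$. Multiplication by $\chi_0$ identifies the dual group of $[T]$ with the set of all such extensions, and we write $d\chi$ for the dual Haar measure on this set.

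Let $U$ be the image of $\cO^\times$ in $[T]$, which is a compact open subgroup. The set $\cX$ is either empty or a coset of the annihilator of $U$. Hence $\vol(\cX)\leq\vol(U)^{-1}$. Write $D=\fd+2\sum_vc_v\,v$. The index of $\cO_v^\times$ in $O_{K_v}^\times$ is at most $2q_v^{c_v}$, and it is $1$ if $c_v=0$. By \eqref{units} and \eqref{divisor} we get
\begin{equation}\label{volume}
\vol(\cX)\ll\Delta^\eps\,\nm{D}^{1/2}\nm{\fd}^{-1/2}.
\end{equation}

Consider the two functions on $[T]$ given by
\[
t\longmapsto\phi(t)\chi_0(t),\qquad t\longmapsto\sum_{\gamma\in T(k)}(f\chi_0)(\gamma t).
\]
Both are locally constant and integrable. For the first, we use that $[T]$ is compact if $K$ is a field and that $\phi$ is cuspidal otherwise. For the second, we use Lemma \ref{coefficient}. Their Fourier transforms are $P_\chi(\phi)$ and $I_\chi(\phi)$. These vanish outside $\cX$, because $\phi$ and $f$ transform by $\xi$ under $\cO^\times$. Fourier inversion gives
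\begin{equation}\label{inversion}
\phi(1)=\int_{\cX}P_\chi(\phi)\,d\chi,\qquad\sum_{\gamma\in T(k)}(f\chi_0)(\gamma)=\int_{\cX}I_\chi(\phi)\,d\chi .
\end{equation}

By \eqref{period}, Proposition \ref{lindelof} and \eqref{divisor}, for $\chi\in\cX$ we have
\[
|P_\chi(\phi)|^2\ll\Delta^\eps\nm{\fd}^{1/2}I_\chi(\phi).
\]
We integrate this and apply the second identity in \eqref{inversion} together with Lemma \ref{coefficient}. This yields
\begin{equation}\label{restriction}
\int_{\cX}|P_\chi(\phi)|^2\,d\chi\ll\Delta^\eps\nm{\fd}^{1/2}\nm{\phi}_2^2 .
\end{equation}
Finally, we apply the Cauchy-Schwarz inequality to the first identity in \eqref{inversion}, and use \eqref{volume} and \eqref{restriction}:
\[
|\phi(1)|^2\leq\vol(\cX)\int_{\cX}|P_\chi(\phi)|^2\,d\chi\ll\Delta^\eps\nm{D}^{1/2}\nm{\phi}_2^2 .
\]
This proves Theorem \ref{pointwise}. \qed

\section{Proof of the lower bounds}

\begin{proof}[Proof of Theorem \ref{division}(2)]
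Fix a maximal order $M$. The intersection $\Gamma$ of $G(k)$ with the image of $M^\times$ in $G(\A)$ is finite. Let $v$ be a place at which $B$ splits, with $q_v$ large. Let $R_v:=O_v+\varpi_vM_v$, and let $R$ agree with $M$ elsewhere. Then $\nm{N}\asymp_Bq_v^3$ and $M^\times/R^\times\cong\PGL_2(\F_{q_v})$.

This group acts on the finite set $Y:=G(k)\backslash G(\A)/R^\times$. The stabilizer of the identity coset has order at most $\#\Gamma$, so $\PSL_2(\F_{q_v})$ acts nontrivially. The space of functions on $Y$ is the direct sum of the spaces $\pi^{R^\times}$, where $\pi$ runs over the automorphic representations of $G(\A)$. Hence some $\pi^{R^\times}$ contains an irreducible representation $V$ of $\PGL_2(\F_{q_v})$ which is nontrivial on $\PSL_2(\F_{q_v})$. Such a representation has dimension $d\geq q_v-1$. In particular $\pi_v$ is not a character, so $\pi$ is infinite dimensional.

Let $\phi_1,\dots,\phi_d$ be an orthonormal basis of $V$. The function $\sum_i|\phi_i|^2$ has mean $d$, so it takes a value $b\geq d$ at some point $g$. The eigenform $\phi:=\sum_i\overline{\phi_i(g)}\,\phi_i$ satisfies $\phi(g)=\nm{\phi}_2^2=b$. Therefore
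\[
\nm{\phi}_\infty/\nm{\phi}_2\geq\sqrt{q_v-1}\gg_B\nm{N}^{1/6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}(2)]
As in \cite{T1}, we exhibit a large value of a Whittaker function. Fix a ramified quadratic extension $K/k$, with discriminant $\fd$, and a place $v$ which splits in $K$. Let $w$ be a place above $v$, and let $n\geq1$. Choose a character of the units of $K_w$ which has conductor exponent $2n$ and is trivial on $\F_q^\times$. It extends to a unitary Hecke character of $K$ ramified only at $w$. This character differs from its Galois conjugate, so its automorphic induction $\pi$ is cuspidal. The conductor of $\pi$ is $N=2n\,v+\fd$, and $\omega_v$ has conductor exponent $2n$. Let $\phi$ be the newform in $\pi$.

Let $W=\prod_uW_u$ be the Whittaker function of $\phi$, so that $|W(g)|\leq\nm{\phi}_\infty$ for all $g$. Write $a(t):=\left(\begin{smallmatrix}t&0\\0&1\end{smallmatrix}\right)$, and define
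\[
h_u:=\sup_{g\in\GL_2(k_u)}|W_u(g)|^2\Big/\int_{k_u^\times}|W_u(a(t))|^2\,d^\times t,\qquad\vol(O_u^\times)=1 .
\]
The denominator is the square of an invariant norm. Thus $h_u$ is unchanged by translating $W_u$ or by changing the additive character, and we may compute it with an unramified $\psi_u$. The union $S$ of $S_0$ and the support of $N$ is independent of $n$. The Rankin-Selberg formula for $\nm{\phi}_2^2$ and Proposition \ref{lindelof} give
\[
\frac{\nm{\phi}_\infty^2}{\nm{\phi}_2^2}\gg\frac{1}{L^S(1,\Ad\pi)}\prod_{u\in S}h_u\gg\nm{N}^{-\eps}\prod_{u\in S}h_u .
\]
A tempered newvector has $W_u(a(\varpi_u^j))=0$ for $j<0$ and $|W_u(a(\varpi_u^j))|\leq(j+1)q_u^{-j/2}|W_u(1)|$ for $j\geq0$. Hence $h_u\gg1$ for every $u$.

It remains to show that $h_v\gg q_v^n$. The matrix
\[
e:=\begin{pmatrix}1&\varpi_v^{-n}\\-\varpi_v^n&-1\end{pmatrix}
\]
is nilpotent. For $x\in\varpi_v^nO_v$, the element $1+xe$ is a unit of the standard Eichler order of level $\varpi_v^{2n}$, and it acts on the newvector by $\omega_v(1-x)$. As a function of $x\in\varpi_v^nO_v$ this is an additive character, equal to $\psi_v(t_0x)$ for some $t_0$ with $\ord_v(t_0)=-2n$. Since $e$ is conjugate to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, some translate $W'$ of $W_v$ satisfies
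\[
\psi_v(tx)\,W'(a(t))=\psi_v(t_0x)\,W'(a(t))\qquad(x\in\varpi_v^nO_v).
\]
So $W'(a(t))$ is supported on $t_0(1+\varpi_v^nO_v)$, which has measure at most $\frac32q_v^{-n}$. This gives $h_v\geq\frac23q_v^n\gg\nm{N}^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{classical}}

We follow the function field proof, with Minkowski's theorem in place of Riemann-Roch. In this section implied constants depend only on $\eps$. Normalize $\nm{\phi}_2=1$, and put $\nu:=(1+\lambda)^{1/2}$ and $\Delta:=2N\nu$. In case (2) we take $R=\Mat_2(\Z)$ and $N=1$.

Write $B_\infty^0=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k$ is the Lie algebra of the compact torus fixing $\phi$ and $\mathfrak p$ is its orthogonal complement. Define the norm
\[
|x|_\nu:=\max\big\{|\nrd x_{\mathfrak k}|^{1/2},\ \nu\,|\nrd x_{\mathfrak p}|^{1/2}\big\}.
\]
Since $\mathfrak k$ annihilates $\phi$, the eigenvalue equation gives $\nm{x\phi}_2\ll|x|_\nu$, where $x\phi$ is the Lie derivative.

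Let $g=g_\infty g_f\in B_\A^\times$, and put $\Lambda:=B^0\cap g_f\widehat Rg_f^{-1}$. The lattice $g_\infty^{-1}\Lambda g_\infty$ has covolume $\asymp N$, and the unit ball of $|\cdot|_\nu$ has volume $\asymp\nu^{-2}$. Hence there is a nonzero $y\in\Lambda$ with
\begin{equation}\label{minkowski}
H:=|g_\infty^{-1}yg_\infty|_\nu\ll(N\nu^2)^{1/3}.
\end{equation}

Suppose first that $\delta:=|y^2|$ is nonzero. We will show that
\begin{equation}\label{goal}
|\phi(g)|^2\ll\Delta^\eps H,
\end{equation}
which suffices by \eqref{minkowski}. Let $K:=\Q[y]$, with discriminant $d_K$, and let $c$ be the conductor of $\Z[y]$, so that $c^2|d_K|=4\delta$. Put
\[
\Phi:=\pi(g)\phi,\qquad Y:=y/\sqrt\delta,\qquad A:=2H/\sqrt\delta,\qquad\Phi':=A^{-1}Y\Phi .
\]
Since $1\leq\delta\leq2H^2$, we have $1\leq A\ll\Delta$ and $\nm{\Phi'}_2\ll1$. Let $S$ consist of $\infty$ and the primes dividing $2N\delta$. At finite places we normalize measures as before, and on $T(\R)$ we use the Haar measure $ds$ in the parameter $\exp(sY)$. Let $U$ be the image of $\widehat\Z[y]^\times$ in the finite adelic points of $T$, and let $\cX$ be the set of unitary characters of $[T]$ which are trivial on $U$. For $\chi\in\cX$, define $\tau\in\R$ by $\chi(\exp(sY))=e^{i\tau s}$.

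Waldspurger's formula \cite{Wa}, or the Hecke integral if $K$ is split, gives \eqref{period} for $\Phi$ and $\Phi'$, with $q^{g_X-1}\nm{\fd}^{1/2}$ replaced by a bounded multiple of $|d_K|^{1/2}$. The analytic conductor of $\pi\times\chi$ is at most $(\Delta(1+|\tau|))^{O(1)}$. We have $L^S(1,\Ad\pi)\gg\Delta^{-\eps}$ by \cite{HL}, together with Siegel's theorem in the dihedral case. By the bound $7/64$ toward the Ramanujan conjecture \cite{KS}, omitting the Euler factors at $S$ costs at most $\Delta^\eps$. The Lindel\"of hypothesis therefore gives
\[
|P_\chi(\Psi)|^2\ll\big(\Delta(1+|\tau|)\big)^\eps|d_K|^{1/2}I_\chi(\Psi)\qquad(\Psi\in\{\Phi,\Phi'\}).
\]
Integration by parts shows that $|P_\chi(\Phi')|=A^{-1}|\tau|\,|P_\chi(\Phi)|$. Also $(1+|\tau|)^\eps\ll A^\eps(1+\tau^2/A^2)^{1/4}$ for $\eps\leq1/2$. Adding the two inequalities, and writing $w(\chi):=(1+\tau^2/A^2)^{3/4}$, we obtain
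\begin{equation}\label{weighted}
w(\chi)|P_\chi(\Phi)|^2\ll\Delta^\eps|d_K|^{1/2}\big(I_\chi(\Phi)+I_\chi(\Phi')\big).
\end{equation}

Lemma \ref{coefficient} holds for $\Phi$ and $\Phi'$, with the following changes to its proof. At a finite place, take $V_p$ to be the vectors fixed by the units of $g_pR_pg_p^{-1}$. By \cite{KS}, the local matrix coefficients lie in $L^4$, so the bound of \cite{CHH} holds with $\Xi_v^{1/2}$ in place of $\Xi_v$. If $K$ splits at $\infty$, we use this bound there as well. The translates of $\Psi$ under the $g_\infty$-conjugate of the maximal compact subgroup span a space of bounded dimension, so we gain a factor $O(e^{-|s|/4})$ on both components of $T(\R)$. Finally, in place of \eqref{units}, there are only $O(1)$ elements $\gamma\in T(\Q)$ which lie in $T_p^c$ for all $p$ and have $|s|\leq1$. Indeed, $\gamma/\overline\gamma$ is then a unit of $K$ with bounded archimedean absolute values.

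It follows that the periodization of $f$ is continuous and integrable on $[T]$. Its Fourier transform is nonnegative, so Fourier inversion applies and gives $\int_{\cX}I_\chi(\Psi)\,d\chi\ll\Delta^\eps$. Thus by \eqref{weighted},
\begin{equation}\label{classicalL2}
\int_{\cX}w(\chi)|P_\chi(\Phi)|^2\,d\chi\ll\Delta^\eps|d_K|^{1/2}.
\end{equation}

Next, for $\tau_0\in\R$ consider the function $e^{-i\tau_0s}$ on $\{\exp(sY):|s|\leq1/2\}\times U$, extended by zero. Its periodization on $[T]$ has squared $L^2$-norm $O(\vol(U))$. Its Fourier transform is $\gg\vol(U)$ at each $\chi\in\cX$ with $|\tau-\tau_0|\leq1$. By Plancherel's formula, these $\chi$ form a set of measure $\ll\vol(U)^{-1}\ll\Delta^\eps c$. Summing over $\tau_0\in\Z$ gives
\[
\int_{\cX}w(\chi)^{-1}\,d\chi\ll\Delta^\eps cA .
\]
We combine this with \eqref{classicalL2}, Fourier inversion and the Cauchy-Schwarz inequality to get
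\[
|\phi(g)|^2=\Big|\int_{\cX}P_\chi(\Phi)\,d\chi\Big|^2\ll\Delta^\eps\,cA\,|d_K|^{1/2}=4\Delta^\eps H .
\]
This proves \eqref{goal}, and with it part (1).

It remains to treat the case $y^2=0$ in part (2). Here we may take $g_f=1$ and $g_\infty\in\SL_2(\R)$, and we put $z:=g_\infty i$. Then $y$ is a nonzero integer multiple of $\gamma^{-1}\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\gamma$ for some $\gamma\in\SL_2(\Z)$. The Iwasawa decomposition of $\gamma g_\infty$ shows that $H\geq\nu/(2\operatorname{Im}\gamma z)$. Hence $\operatorname{Im}\gamma z\gg\nu^{1/3}$ by \eqref{minkowski}. The standard bound from the Fourier expansion (see \cite{T2}) now gives
\[
|\phi(z)|=|\phi(\gamma z)|\ll\nu^\eps\Big(\Big(\frac{\nu}{\operatorname{Im}\gamma z}\Big)^{1/2}+\nu^{1/6}\Big)\ll\nu^{1/3+\eps},
\]
which proves part (2). \qed

\end{document}
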